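\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\bH}{\mathbf H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Chebyshev's theorem for thin groups]{Chebyshev's theorem for thin groups of toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how quickly the orbit of a given point becomes dense under a group of automorphisms of a torus. For every non-elementary subgroup of $\SL_2(\Z)$, and every strongly irreducible transverse subgroup of $\SL_d(\Z)$, we prove that \emph{every} infinite orbit approximates almost every point with the best exponent that the growth of the group allows. In dimension two we also obtain an explicit exponent which is valid for all infinite orbits and all targets.
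\end{abstract}

\maketitle

\section{Introduction}

The theory of \emph{inhomogeneous Diophantine approximation} begins with a theorem of Chebyshev. If $x\in\R/\Z$ is irrational then, for any $y\in\R/\Z$, the inequality
$$\dist(qx,y)<3/|q|$$
has infinitely many solutions $q\in\Z$. The exponent of $q$ cannot be improved for almost any $y$, simply because there are too few multipliers. Thus every irrational $x$, whatever its Diophantine type, attains the exponent predicted by counting.

Our aim is to prove a theorem of this kind when the multipliers come from a group $\Gamma<\SL_d(\Z)$, $d\ge2$, acting on $\T^d=\R^d/\Z^d$. Write $\|\cdot\|$ for the Euclidean operator norm, and put
$$\Gamma_T=\{\gamma\in\Gamma:\|\gamma\|\le T\},\qquad
\delta=\limsup_{T\to\infty}\frac{\log\#\Gamma_T}{\log T}.$$
For $d=2$ this is twice the critical exponent of $\Gamma$ as a Fuchsian group. Given $x,y\in\T^d$, let $\omega(x,y)$ be the supremum of those $w$ for which
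$$\dist(\gamma x,y)<\|\gamma\|^{-w}$$
has infinitely many solutions $\gamma\in\Gamma$. By the Borel--Cantelli lemma, for every $x$ we have
\begin{equation}\label{trivial}
\omega(x,y)\le\delta/d\qquad\text{for almost every }y.
\end{equation}

We call $x$ \emph{irrational} if $x\notin\Q^d/\Z^d$; all other points have finite orbits. Suppose that $\Gamma$ is strongly irreducible, meaning that its finite index subgroups act irreducibly on $\R^d$, and that it contains a proximal element. Guivarc'h and Starkov \cite{GS} and Muchnik \cite{Mu} showed that every irrational point then has a dense orbit. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} made this quantitative, with small unspecified exponents. Ghosh, Gorodnik and Nevo \cite{GGN} found the exact exponent for $\Gamma=\SL_2(\Z)$ and almost every pair $(x,y)$. For thin groups the closest earlier results are the following (Theorems A and C in \cite{Fi}), the second of which rests on \cite{BFLM}.

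\begin{theorem}[Finkelshtein]\label{Fink}
\begin{enumerate}
\item If $\Gamma<\SL_2(\Z)$ then for every $y$ we have $\omega(x,y)=\delta/2$ for almost every $x$.
\item If $\Gamma<\SL_d(\Z)$ is strongly irreducible and contains a proximal element, then there is $c_\Gamma>0$ with the following property. If $\dist(x,p/q)<q^{-M}$ is soluble for only finitely many $q$, then $\omega(x,y)\ge c_\Gamma/M$ for every $y$.
\end{enumerate}
\end{theorem}

The first statement is sharp but does not apply to any specified starting point. The second does, but its exponent is not explicit and it says nothing about Liouville points. This leaves the problem of deciding which orbits attain the bound \eqref{trivial}. We solve it completely in dimension two, and for a large class of groups in every dimension.

To describe that class, suppose that the ratio of the two largest singular values tends to infinity along every sequence of distinct elements $\gamma_n\in\Gamma$. After passing to a subsequence,
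$$\gamma_n/\|\gamma_n\|\to M^+\qquad\text{and}\qquad\gamma_n^{-1}/\|\gamma_n^{-1}\|\to M^-,$$
where $M^\pm$ have rank one. We call $(\operatorname{im}M^+,\ker M^-)$ the \emph{attracting flag} of the sequence and $(\operatorname{im}M^-,\ker M^+)$ its \emph{repelling flag}. Each consists of a line and a hyperplane containing it. The flags which arise form a compact $\Gamma$-invariant set $\Lambda$. Following \cite{CZZ}, we say that $\Gamma$ is \emph{transverse} if, in addition, $\ell\not\subset\Pi'$ whenever $(\ell,\Pi)$ and $(\ell',\Pi')$ are distinct points of $\Lambda$. Examples are all subgroups of $\SL_2(\Z)$, all projective Anosov subgroups of $\SL_d(\Z)$, and all subgroups preserving a quadratic form of signature $(d-1,1)$. Finite generation is not required. Here is our main result.

\begin{theorem}\label{main}
Let $\Gamma<\SL_d(\Z)$ be strongly irreducible and transverse. Then for every irrational $x\in\T^d$,
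$$\omega(x,y)=\delta/d\qquad\text{for almost every }y\in\T^d.$$
Moreover, for $w>\delta/d$ the set $\{y:\omega(x,y)\ge w\}$ has Hausdorff dimension $\delta/w$.
\end{theorem}

\noindent When $d=2$ the hypothesis just says that $\Gamma$ is non-elementary. In this case we can reach every target, with an exponent which is explicit, although we do not claim that it is sharp.

\begin{theorem}\label{alltargets}
Let $\Gamma<\SL_2(\Z)$ be non-elementary. Then for every irrational $x\in\T^2$ and every $y\in\T^2$,
$$\omega(x,y)\ge\frac{\delta^2}{4\delta+4}.$$
\end{theorem}

\noindent For $\SL_2(\Z)$ itself this is $1/3$, the exponent obtained by Laurent and Nogueira \cite{LN} for the action of that group on the plane. Both theorems are deduced from a finitary covering statement.

\begin{theorem}\label{cover}
Let $\Gamma$ be as in Theorem \ref{main} and let $\eps>0$. There is $c>0$ such that the following holds for all large $Q$. If $x\in\T^d$ satisfies
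\begin{equation}\label{dioph}
\dist(x,p/q)>Q^{-3}\qquad(p\in\Z^d,\ 1\le q\le Q),
\end{equation}
then for some $T\in[Q^c,Q^{1/c}]$ the balls of radius $T^{-\delta/d+\eps}$ about the points of $\Gamma_Tx$ cover $\T^d$, apart from a set of measure at most $T^{-c}$.
\end{theorem}

We note that transversality cannot simply be dropped. For $\Gamma=\SL_d(\Z)$ we have $\delta/d=d-1$. However if $x=(\alpha,0,\dots,0)$ then $\Gamma_Tx$ has $O(T^d)$ points, so $\omega(x,y)\le1$ for almost every $y$. Also, the covering in Theorem \ref{cover} does not hold for all large $T$ when $x$ is extremely well approximable by rational points.

As in \cite{BFLM,BH1}, the proof combines Bourgain's projection theorem with a spectral gap. The projection theorem gives only a small gain, and the difficulty is to extract a sharp exponent from it. We show that, unless a piece of the orbit is already as evenly spread as its size permits, the approximate position of a point reveals the last group elements that were applied to it. Consequently no entropy is lost to collisions, and the piece grows at the full rate of the group until it is evenly spread. The idea that a point determines the direction in which the measure around it has been stretched is due to Hochman and Rapaport \cite{HR}, who proved this for planar self-affine measures of dimension less than two.

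\section{Optimal Covering Theorem}

\subsection{Basic setup}
Throughout this section $\Gamma$ is as in Theorem \ref{main}. Passing to a subgroup of finite index does not change $\delta$, so we assume that the Zariski closure of $\Gamma$ is connected. This closure is reductive, by irreducibility. Its centre commutes with a matrix of rank one and therefore consists of scalars. Hence it is semisimple, and by a theorem of Tits \cite{Ti}, $\Gamma$ has a finitely generated Zariski dense subgroup.

We first replace $\Gamma$ by a free semigroup of almost the same growth. Closely related constructions appear in \cite{Sk}; we include a proof of the form that we need.

\begin{Prop}\label{schottky}
For every $\eps>0$ there are a finite set $\cA\subset\Gamma$ and a non-empty compact set $B\subset\Lambda$ such that
\begin{enumerate}
\item the sets $aB$, $a\in\cA$, are pairwise disjoint subsets of $B$,
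\item $\cA$ generates a Zariski dense subgroup of $\Gamma$, and
\item $\#\cA\ge K^{\delta-\eps}$, where $K=\max_{a\in\cA}\|a\|$.
\end{enumerate}
\end{Prop}

\begin{proof}
By transversality, a sequence with attracting flag $\xi^+$ and repelling flag $\xi^-$ converges to the constant map $\xi^+$, uniformly on compact subsets of $\Lambda\setminus\{\xi^-\}$. By strong irreducibility, the orbit of a line is never contained in a finite union of proper subspaces. We use both facts freely.

By the pigeonhole principle there are $T_n\to\infty$ and sets $E_n\subset\Gamma$, consisting of $T_n^{\delta+o(1)}$ elements of norm $\asymp T_n$, along which $\gamma/\|\gamma\|$ and $\gamma^{-1}/\|\gamma^{-1}\|$ converge uniformly. Let $\xi^\pm$ be the corresponding flags. Multiplying on the left by a fixed element, we may assume that $\xi^+\ne\xi^-$. Let $B$ be a compact neighbourhood of $\xi^+$ in $\Lambda\setminus\{\xi^-\}$.

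Let $c_0=1,c_1,\dots,c_m$ generate a Zariski dense subgroup, with $c_i\ne\pm c_j$ for $i\ne j$. Choose $g\in\Gamma$ so that the flags $c_ig\xi^+$ are distinct from each other and from $\xi^-$. Let $B_i$ be disjoint compact neighbourhoods of these flags in $\Lambda\setminus\{\xi^-\}$, with union $B'$. Fix an element $e_0$ of some $E_n$ for which $c_ige_0B\subset B_i$ for all $i$. For large $n$ we have $eB'\subset B$ for all $e\in E_n$.

We claim that if $e,e'\in E_n$ and $eB'\cap e'B'\neq\emptyset$, then $e^{-1}e'$ lies in a finite set independent of $n$. Otherwise, along a subsequence, there are $\gamma_n=e_n^{-1}e_n'\to\infty$ with $\gamma_nB'\cap B'\ne\emptyset$. Either the attracting or the repelling flag of $(\gamma_n)$ must lie in $B'$, and by exchanging $e_n$ and $e_n'$ we may suppose that the attracting one does. Its line is then not in the hyperplane of $\xi^-$. Hence $\|e_n'\|=\|e_n\gamma_n\|\gg\|e_n\|\|\gamma_n\|$, which is false.

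We can therefore choose $E_n'\subset E_n$, with $\#E_n'\gg\#E_n$, such that the sets $eB'$, $e\in E_n'$, are disjoint. For large $n$ the set
$$\cA=\{ec_ige_0:e\in E_n',\ 0\le i\le m\}$$
satisfies (1) and (3). It satisfies (2) because the group it generates contains each $(ge_0)^{-1}c_i(ge_0)$.
\end{proof}

Fix such $\cA$ and $B$. From now on constants may depend on them. Put $h=\log\#\cA>0$, choose $b\ge1$ with $\|a^{\pm1}\|\le e^b$ for all $a\in\cA$, and set
$$A=3bd,\qquad U=5A,\qquad L=\lceil dU/h+U+2\rceil .$$
By (1), the set $\cA^n$ of products of $n$ letters has $e^{hn}$ elements. Most of this section is devoted to the following statement.

\begin{Prop}\label{key}
Let $\eta>0$, let $N$ be a sufficiently large integer, and put $R=e^N$. Suppose that
\begin{equation}\label{dioph2}
\dist(x,p/q)>R^{-4A}\qquad(p\in\Z^d,\ 1\le q\le R^A).
\end{equation}
Then for some $n\in[N,LN]$ the $e^{-hn/d}$-neighbourhood of $\cA^nx$ has measure at least $e^{-\eta n}$.
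\end{Prop}

Fix a flag $(\ell_0,\Pi_0)\in B$, a unit vector $v_0\in\ell_0$, and a unit linear form $\varphi_0$ with kernel $\Pi_0$. Suppose that two words $g,\tilde g\in\cA^n$ differ in one of their $j$ leftmost letters. Then
\begin{equation}\label{angle}
\sin\angle(g\ell_0,\tilde g\Pi_0)\gg e^{-2bj}.
\end{equation}
For $j=1$ this follows from (1), transversality and compactness. Each common letter on the left reduces the sine by a factor of at most $e^{2b}$.

Let $\PP$ be the law of a sequence $a_1,a_2,\dots$ of independent uniform letters from $\cA$. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of $g_n=a_n\cdots a_1$; their sum is zero. We call $k$ a \emph{gap} if $\lambda_k>\lambda_{k+1}$. The semigroup generated by $\cA$ is strongly irreducible and proximal, as are its transpose and its inverse transpose. We use the following standard facts, due to Furstenberg, Oseledets, Guivarc'h and Raugi (see \cite{BQ,Os}).
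\begin{enumerate}
\item[(R1)] Both $1$ and $d-1$ are gaps. We have $\frac1n\log\|g_nv\|\to\lambda_1$ and $\frac1n\log\|\varphi g_n^{-1}\|\to-\lambda_d$ in probability, uniformly over unit vectors $v$ and unit forms $\varphi$.
\item[(R2)] For each gap $k$ there is, almost surely, a subspace $V_k=V_k(a_1,a_2,\dots)$ of codimension $k$ such that $a_1V_k=V_k(a_2,a_3,\dots)$ and, uniformly in $z$,
\begin{align*}
\|g_nz\|&\le e^{\lambda_{k+1}n+o(n)}\|z\|&&(z\in V_k),\\
\|g_nz\|&\ge e^{\lambda_kn-o(n)}\|z\|&&(z\in V_k^\perp).
\end{align*}
\item[(R3)] For some $\kappa>0$, the probability that the line $V_1^\perp$ makes an angle at most $\rho$ with a given hyperplane is $O(\rho^\kappa)$, uniformly in the hyperplane.
\end{enumerate}

\subsection{Projection theorems}
Let $\pi_W$ denote the orthogonal projection with kernel $W$, and let $\mathcal N_r$ denote the covering number at scale $r$. The following is Bourgain's theorem \cite{Bo}, in the form given by the case of lines in \cite[Theorem 1]{He}.

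\begin{theorem}\label{bourgain}
Given $0<\alpha<d$ and $\kappa>0$ there is $\eps_0>0$ such that the following holds for small $r$. Let $E$ be a subset of the unit ball of $\R^d$ with $\mathcal N_r(E)\ge r^{-\alpha+\eps_0}$, and let $\nu$ be a probability measure on lines. Suppose, for all $\rho\ge r$, all points $z$ and all hyperplanes $W$, that
$$\mathcal N_r(E\cap B(z,\rho))\le r^{-\eps_0}\rho^\kappa\mathcal N_r(E),\qquad
\nu\{\ell:\sin\angle(\ell,W)\le\rho\}\le r^{-\eps_0}\rho^\kappa .$$
Then for all $\ell$ outside a set of $\nu$-measure at most $r^{\eps_0}$, every $E'\subset E$ with $\mathcal N_r(E')\ge r^{\eps_0}\mathcal N_r(E)$ satisfies $\mathcal N_r(\pi_{\ell^\perp}E')\ge r^{-\alpha/d-\eps_0}$.
\end{theorem}

We also need an estimate without a gain, for projections of any rank. Such estimates were obtained from submodularity by B\'enard and He \cite{BH2} and by Lin \cite{Lin}. We give a short proof along these lines, arranged like the polarization construction of Ar\i kan \cite{Ar}. Write $H(X;r)$ for the Shannon entropy of a bounded random vector $X$ with respect to cubes of side $r$.

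\begin{Prop}\label{subcrit}
Let $k$ be a gap, let $\nu_k$ be the law of $V_k$, and let $\eps>0$. There are an integer $n$ and a measurable function $D$, finite $\nu_k^n$-almost everywhere, such that
$$\frac1n\sum_{i=1}^nH(\pi_{W_i}X;r)\ge\Big(\frac kd-\eps\Big)H(X;r)-D(W_1,\dots,W_n)$$
for all $X$ and $r$.
\end{Prop}

\begin{proof}
Among the irreducible algebraic subsets of the Grassmannian with positive $\nu_k$-measure, consider those of least dimension. Any two meet in a null set, so the largest measure among them is attained, by finitely many. Since $\nu_k(\cV)$ is the average of the numbers $\nu_k(a\cV)$, these finitely many sets are permuted by $\cA$. By Zariski connectedness each of them is $\Gamma$-invariant. Let $\cV$ be one of them. The event $V_k\in\cV$ is shift invariant, so $\nu_k(\cV)=1$. Proper algebraic subsets of $\cV$ are null, and by Fubini's theorem so are those of $\cV^n$.

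Given $n=2^j$ subspaces $W_i$, define subspaces $W_\sigma$, $\sigma\in\{+,-\}^j$, recursively. If the two halves of the list produce $(W_\sigma)$ and $(W'_\sigma)$, put
$$W_{\sigma+}=W_\sigma+W_\sigma',\qquad W_{\sigma-}=W_\sigma\cap W_\sigma'.$$
The sum of the codimensions is unchanged, so it equals $nk$. Each of $\pi_WX$ and $\pi_{W'}X$ determines $\pi_{W+W'}X$, and together they determine $\pi_{W\cap W'}X$, in every case by a linear map. Submodularity of entropy therefore gives
\begin{equation}\label{submod}
\sum_\sigma H(\pi_{W_\sigma}X;r)\le\sum_iH(\pi_{W_i}X;r)+O_{W_1,\dots,W_n}(1).
\end{equation}

On a non-empty Zariski open subset of $\cV^n$, each $W_\sigma$ has constant dimension and is a regular $\Gamma$-equivariant function of the $W_i$. Unless that dimension is $0$ or $d$, the function is not constant, by irreducibility. Two independent copies then almost surely differ, and $\dim W_{\sigma+}>\dim W_\sigma$. Thus $W_\sigma$ is almost surely $0$ or $\R^d$ whenever $\sigma$ contains $d$ consecutive plus signs. For large $j$ this accounts for all but $\eps n$ of the $\sigma$. Counting codimensions, at least $(k/d-\eps)n$ of the $W_\sigma$ are zero, and the result follows from \eqref{submod}.
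\end{proof}

\subsection{Entropy profile}
Suppose that Proposition \ref{key} fails for some $\eta$, for infinitely many $N$, and for points $x=x^{(N)}$. Limits in $N$ will be taken along a fixed non-principal ultrafilter on this set of integers. We write $X\lesssim Y$ for $X\le R^{o(1)}Y$.

First we record what \eqref{dioph2} gives. The elements of
$$\Sigma=\{\sigma\in\Gamma:\|\sigma\|\le R^{2b},\ \dist(\sigma x,x)\le R^{2b-U}\}$$
have a common fixed unit vector $v_N\in\R^d$. Indeed, if they did not, we could form an invertible integer matrix $M$ from $d$ rows of the matrices $\sigma-1$. Its entries would be $O(R^{2b})$, and $Mx$ would be within $O(R^{2b-U})$ of $\Z^d$. By Cramer's rule $x$ would be within $O(R^{2bd-U})$ of a rational point with denominator $O(R^{2bd})$, contrary to \eqref{dioph2}.

Let $m=m(N)$ tend to infinity slowly, and write $\hat t=\lfloor mt\rfloor/m$ and $n(t)=\lfloor N\hat t\rfloor$. For $0\le s\le t\le L$ define
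$$g_{s,t}=a_{n(t)}\cdots a_{n(s)+1},\qquad x_t=g_{0,t}x,\qquad F_s=(a_j)_{j>n(s)}.$$
We identify $\T^d$ with $[0,1)^d$. For $z\in\R^d$ and $u\ge0$, let $[z]_u$ be the dyadic cube containing $z$ whose side is the largest power of $2$ not exceeding $R^{-\hat u}$. We call $u$ its \emph{depth}. The rounding changes our estimates only by factors $R^{o(1)}$.

By (R1), (R2) and the definition of the $\lambda_j$, the following hold with probability at least $1/2$, uniformly in $s\le t$, if $m$ grows slowly enough. Here $g=g_{s,t}$, $\tau=t-s$, and $\mathbf e=(1,0,\dots,0)$.
\begin{equation}\label{typical}
\begin{gathered}
\|g\|,\ \|gv_0\|,\ \|gv_N\|,\ \|g\mathbf e\|=R^{\lambda_1\tau+o(1)},\\
\|{\textstyle\bigwedge^2}g\|=R^{(\lambda_1+\lambda_2)\tau+o(1)},\qquad
\|g^{-1}\|,\ \|\varphi_0g^{-1}\|=R^{-\lambda_d\tau+o(1)},\\
\|gz\|\lesssim R^{\lambda_{k+1}\tau}\|z\|\ \text{ on }V_k(F_s),\qquad
\|gz\|\gtrsim R^{\lambda_k\tau}\|z\|\ \text{ on }V_k(F_s)^\perp .
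\end{gathered}
\end{equation}
Each value of the pair $(g_{s,t},[x_t]_u)$ has $\PP$-probability between $R^{-hL}$ and $1$. We partition the event \eqref{typical} by specifying the probability of the observed value to within a factor $R^{1/m}$, for all $s,t,u\in[0,L]$ with $s\le t$. One part $S$ has
$$\PP(S)\ge\varsigma:=\tfrac12(hLm+1)^{-(Lm+1)^3}.$$
We require $m$ to grow so slowly that $\varsigma=R^{-o(1)}$ and that, in the notation of Proposition \ref{subcrit},
\begin{equation}\label{slow}
\varsigma^{-2n}\,\nu_k^n\{D>\sqrt N\}\to0
\end{equation}
for each gap $k$ and each $\eps\in\{1,\frac12,\frac13,\dots\}$.

From now on entropies are computed for the conditional law $\PP_S=\PP(\,\cdot\mid S)$, and we write $\bH=\lim H/N$. We say that one random variable \emph{determines} another if, on $S$, each value of the first is compatible with $\lesssim1$ values of the second. The corresponding conditional $\bH$ is then zero. Define
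$$f(t,u)=\bH([x_t]_u),\qquad \beta(t,\tau,u)=\bH\big(g_{t-\tau,t}\mid[x_t]_u\big),$$
and put $\Delta(t;u,u')=f(t,u')-f(t,u)$.

The choice of $S$ has three consequences. First, for any random variable $W$,
\begin{equation}\label{markov}
\PP_S\big\{\PP(S\mid W)<\varsigma^2\big\}\le\varsigma .
\end{equation}
Second, suppose that the values taken by a variable on $S$ all have $\PP$-probability $R^{-\theta+o(1)}$. There are then $\lesssim R^\theta$ of them, each of $\PP_S$-probability $\lesssim R^{-\theta}$, so $\bH=\theta$. Hence the values taken on $S$ by $[x_t]_u$ and by $(g_{t-\tau,t},[x_t]_u)$ have $\PP$-probabilities
\begin{equation}\label{uniform}
R^{-f(t,u)+o(1)}\qquad\text{and}\qquad R^{-f(t,u)-\beta(t,\tau,u)+o(1)}
\end{equation}
respectively. Third, the relative entropy of $\PP_S$ with respect to the product measure $\PP$ is $o(N)$. Therefore $\bH(g_{s,t})=h(t-s)$, and
\begin{equation}\label{indep}
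\text{$(a_j)_{j\le n(s)}$ and $F_s$ have mutual information $o(N)$.}
\end{equation}

Clearly $0\le\beta(t,\tau,u)\le h\tau$, and $\beta$ is non-increasing in $u$. Also
$$f(t,0)=0,\qquad f(t,u)\le ht,\qquad 0\le\Delta(t;u,u')\le d(u'-u)\quad(u\le u').$$
Since $g_{s,t}$ and $[x_s]_{u+b(t-s)}$ determine $[x_t]_u$, and similarly in reverse, we have $|f(t,u)-f(s,u)|\le(h+db)(t-s)$. Thus $f$ is Lipschitz.

\begin{Prop}\label{start}
We have $h\le d\lambda_1$ and $f(1,U)=h$.
\end{Prop}

\begin{proof}
Let $v$ be $\mathbf e$ or $v_N$. We claim that $g_{0,1}v$ determines $g_{0,1}$. Suppose that two outcomes in $S$ give the same vector, and let $j\le N$ be the last index at which their letters differ. The words $g=a_j\cdots a_1$ and $\tilde g=\tilde a_j\cdots\tilde a_1$ satisfy $gv=\tilde gv$. Since $j$ is within $o(N)$ of some $n(t)$, \eqref{typical} gives
$$\sin\angle(gv,gv_0)\le\frac{\|\bigwedge^2g\|}{\|gv\|\|gv_0\|}\lesssim e^{-(\lambda_1-\lambda_2)j},$$
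and likewise for $\tilde g$. But $\angle(g\ell_0,\tilde g\ell_0)\gg1$ by \eqref{angle}. So $j=o(N)$, which proves the claim.

The integer vector $g_{0,1}\mathbf e$ takes $\lesssim R^{d\lambda_1}$ values on $S$, so $h\le d\lambda_1$. If two outcomes have the same $[x_1]_U$ then $g_{0,1}^{-1}\tilde g_{0,1}\in\Sigma$, and so $g_{0,1}v_N=\tilde g_{0,1}v_N$. Hence $[x_1]_U$ determines $g_{0,1}$, and $f(1,U)=h$.
\end{proof}

Next we transfer the projection theorems to this setting. For a time $s$ and a gap $k$ write $\pi_k=\pi_{V_k(F_s)}$, and for $0\le u<u'\le L$ put
$$p_k(s;u,u')=\bH\big([\pi_kx_s]_{u'}\mid[x_s]_u,F_s\big).$$

\begin{Prop}\label{proj}
\begin{enumerate}
\item We have $p_k(s;u,u')\ge\frac kd\Delta(s;u,u')$.
\item For each $0<\alpha<d$ there is $\eps>0$ such that, if
$$|\Delta(s;u,v)-\alpha(v-u)|\le\eps(u'-u)\qquad(u\le v\le u'),$$
then $p_1(s;u,u')\ge(\alpha/d+\eps)(u'-u)$.
\end{enumerate}
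\end{Prop}

\begin{proof}
(1) Take $\eps$ as in \eqref{slow}, with the corresponding $n$ and $D$. Sample the first $n(s)$ letters according to $\PP_S$, and then $n$ conditionally independent continuations $F^1,\dots,F^n$. By \eqref{markov}, outside an event of probability at most $\varsigma$ the resulting law has density at most $\varsigma^{-2n}$ with respect to the product law. So by \eqref{slow} we have $D(V_k(F^1),\dots,V_k(F^n))\le\sqrt N$ with probability $1-o(1)$.

Apply Proposition \ref{subcrit} to the law of $x_s$ given $[x_s]_u$ and all the $F^i$, and average. The entropies involved are $O(N)$, so the exceptional event is negligible. By \eqref{indep} and conditional independence, conditioning on the $F^i$ lowers the entropy of $[x_s]_{u'}$ by only $o(N)$. Removing conditions on the left hand side can only increase it. We obtain $p_k\ge(k/d-\eps)\Delta$, and let $\eps\to0$.

(2) Take $\kappa\le\alpha$ as in (R3), let $\eps_0$ be given by Theorem \ref{bourgain}, and put $\eps=\eps_0/3$ and $r=R^{\hat u-\hat u'}$. For a value $C$ of $[x_s]_u$ on $S$, let $E_C$ be the set of centres of the cubes $[x_s]_{u'}\subset C$ which occur on $S$, rescaled to the unit ball. By \eqref{uniform}, a cube of depth $v\in[u,u']$ contains $\lesssim R^{\Delta(s;v,u')}$ of these cubes. By \eqref{markov} and \eqref{uniform}, we have $\#E_C\gtrsim R^{\Delta(s;u,u')}$ with $\PP_S$-probability $1-o(1)$. For these $C$, Theorem \ref{bourgain} applies to $E_C$ and the law of $V_1^\perp$.

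Under $\PP$ the variables $C$ and $F_s$ are independent. So the line $V_1(F_s)^\perp$ is exceptional for $E_C$ with $\PP_S$-probability at most $r^{\eps_0}/\varsigma=o(1)$. By \eqref{markov} with $W=(C,F_s)$, and \eqref{uniform}, for all $(C,F_s)$ outside a set of probability $o(1)$ each point of $E_C$ has conditional $\PP_S$-probability $\lesssim1/\#E_C$. For the remaining $(C,F_s)$, any set of at most $r^{-\alpha/d-\eps}$ values of $[\pi_1x_s]_{u'}$ therefore has conditional probability $\lesssim r^{\eps_0}$, which is $o(1)$. This gives the stated bound on the entropy.
\end{proof}

\subsection{Recovering the last letters}
In this subsection we fix $0<\tau<t\le L$ and write
$$s=t-\tau,\qquad g=g_{s,t},\qquad F=F_s,\qquad \chi=\min\{\lambda_1-\lambda_2,\ \lambda_{d-1}-\lambda_d\}.$$
Let $u>3b\tau$ and $0<\rho\le\chi\tau$, put $u_j=u+\lambda_j\tau$, and assume that $u_1+\rho\le L$. Define
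$$C=[x_t]_u,\quad X=[x_t]_{u+\rho},\quad Y=[\pi_{g\ell_0}x_t]_{u+\rho},\quad Z=[\pi_{g\Pi_0}x_t]_{u+\rho}.$$
Thus $Y$ specifies a tube along the direction most expanded by $g$, and $Z$ specifies a slab across the direction most contracted.

\begin{Prop}\label{step}
We have
\begin{gather}
\frac1d\sum_{j=1}^df(s,u_j)\le f(t,u)+\beta(t,\tau,u)-h\tau\le f(s,u_d)-d\lambda_d\tau,\label{transport}\\
\bH(X\mid g,C,Y)\ge p_1(s;u_1,u_1+\rho),\label{tube}\\
\bH(Z\mid g,C)\le\tfrac1d\Delta(s;u_d,u_d+\rho).\label{slab}
\end{gather}
\end{Prop}

\begin{proof}
Consider two outcomes in $S$ with the same $g$, $C$ and $[x_s]_{u_d}$. If their points $x_s$ differ by $z$, then their points $x_t$ differ by exactly $gz$, since $u>3b\tau$ makes this vector small. Splitting $z$ along $V_k(F)$ and its orthogonal complement, we see from \eqref{typical} that for any gap $k$ and any $v$,
\begin{equation}\label{pullback}
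\|gz\|\lesssim R^{-v},\quad\|z\|\lesssim R^{-v-\lambda_{k+1}\tau}
\quad\Longrightarrow\quad\|\pi_kz\|\lesssim R^{-v-\lambda_k\tau}.
\end{equation}

The middle term of \eqref{transport} is $\bH(C\mid g)$, which equals $\bH(C\mid F)$ by \eqref{indep} at time $t$. The bound on $\|g^{-1}\|$ shows that $(g,C)$ determines $[x_s]_{u_d}$. So, by \eqref{indep} at time $s$,
$$\bH(C\mid F)=f(s,u_d)+\bH(C\mid F,[x_s]_{u_d}).$$
The image under $g$ of a cube of depth $u_d$ is a convex set of volume $\lesssim R^{-du_d}$ which contains a ball of radius $\gtrsim R^{-u}$. It therefore meets $\lesssim R^{-d\lambda_d\tau}$ cubes of depth $u$, and this gives the upper bound in \eqref{transport}.

Now let $k$ be a gap. Given $F$ and $[x_s]_{u_{k+1}}$, the cube $[\pi_kx_s]_{u_k}$ is determined by $[x_s]_{u_k}$, and by \eqref{pullback} it is also determined by $C$. Hence
$$\bH(C\mid F,[x_s]_{u_{k+1}})-\bH(C\mid F,[x_s]_{u_k})\ge p_k(s;u_{k+1},u_k)\ge\frac kd\Delta(s;u_{k+1},u_k).$$
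Summing over the gaps gives the lower bound in \eqref{transport}.

If $\|z\|\lesssim R^{-u_1}$ then $\|gz\|\lesssim R^{-u}$ and
$$\|\pi_{g\ell_0}gz\|=\frac{\|gz\wedge gv_0\|}{\|gv_0\|}\lesssim R^{\lambda_2\tau-u_1}\le R^{-u-\rho}.$$
So $(F,[x_s]_{u_1})$ determines $(g,C,Y)$, and the left hand side of \eqref{tube} is at least $\bH(X\mid F,[x_s]_{u_1})$. By \eqref{pullback} with $k=1$ and $v=u+\rho$, the triple $(X,F,[x_s]_{u_1})$ determines $[\pi_1x_s]_{u_1+\rho}$. This proves \eqref{tube}.

Finally,
$$\|\pi_{g\Pi_0}gz\|=\frac{|\varphi_0(z)|}{\|\varphi_0g^{-1}\|}\lesssim R^{\lambda_d\tau}\|z\|,$$
so $(g,C,[x_s]_{u_d+\rho})$ determines $Z$. The pair $(F,C)$ determines $[x_s]_{u_d}$ and, by \eqref{pullback} with $k=d-1$, also $[\pi_{d-1}x_s]_{u_d+\rho}$. Using \eqref{indep} once more,
$$\bH(Z\mid g,C)=\bH(Z\mid F,C)\le\Delta(s;u_d,u_d+\rho)-p_{d-1}(s;u_d,u_d+\rho),$$
and \eqref{slab} follows from Proposition \ref{proj}(1).
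\end{proof}

If the position of a point leaves its last few letters uncertain, then the point has two histories, and the tube of one crosses the slab of the other. This allows us to play \eqref{tube} against \eqref{slab}.

\begin{Prop}\label{twohist}
If $0<r\le\tau$ and $\beta(t,r,u+\rho)>0$, then
$$p_1(s;u_1,u_1+\rho)\le\tfrac1d\Delta(s;u_d,u_d+\rho)+\beta(t,\tau,u)-\beta(t,\tau,u+\rho)+2br.$$
\end{Prop}

\begin{proof}
Take two outcomes with law $\PP_S$ which have the same $X$ and are conditionally independent given $X$. We mark the second with a tilde. The probability that $g_{t-r,t}=\tilde g_{t-r,t}$ is at most the number of values of $X$ times the largest $\PP_S$-probability of a value of $(g_{t-r,t},X)$. By \eqref{uniform} this is $\lesssim R^{-\beta(t,r,u+\rho)}$, which is $o(1)$.

Outside this event, \eqref{angle} shows that $g\ell_0$ makes an angle $\gtrsim R^{-2br}$ with $\tilde g\Pi_0$. The tube $Y$ and the slab $\tilde Z$ then leave $\lesssim R^{2br}$ possibilities for $X$. Therefore
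$$\bH(X\mid g,\tilde g,C,Y)\le\bH(\tilde Z\mid\tilde g,C)+2br.$$
By the symmetry of mutual information, and conditional independence,
\begin{align*}
\bH(X\mid g,C,Y)-\bH(X\mid g,\tilde g,C,Y)
&=\bH(\tilde g\mid g,C,Y)-\bH(\tilde g\mid X)\\
&\le\beta(t,\tau,u)-\beta(t,\tau,u+\rho).
\end{align*}
Now add these two inequalities and apply \eqref{tube} and \eqref{slab}.
\end{proof}

\subsection{Growth dichotomy}
The limit in $N$ has now been taken, and $o(\tau)$ will refer to $\tau\to0$. Call a time $t\in(0,L)$ \emph{regular} if $f$ is differentiable, as a function of two variables, at $(t,u)$ for almost every $u$. By Rademacher's theorem almost every $t$ is regular.

\begin{Prop}\label{dichotomy}
If $t$ is regular then either
\begin{equation}\label{saturated}
f(t,u)=\min\{du,\ f(t,U)\}\qquad(0\le u\le U),
\end{equation}
or $\partial_tf(t,u)\ge h$ for almost every $u\in(U,U+1)$.
\end{Prop}

\begin{proof}
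Assume that \eqref{saturated} fails. It is enough to prove that
\begin{equation}\label{noloss}
\beta(t,\tau,U)=o(\tau).
\end{equation}
Indeed, the same bound then holds at every depth $u>U$. At a point of differentiability the left hand side of \eqref{transport} is $f(t,u)-\tau\partial_tf(t,u)+o(\tau)$, because the $\lambda_j$ sum to zero. So \eqref{transport} gives $\partial_tf(t,u)\ge h$.

First suppose that $f$ is differentiable at some $(t,u)$ with $0<u<U$ and that $\alpha=\partial_uf(t,u)$ lies in $(0,d)$. Let $\eps$ be given by Proposition \ref{proj}(2), fix an integer $M>3h/(\eps\chi)$, and put $\rho=\chi\tau$. By differentiability we can fix $\tau$ so small that $u>3b\tau$, that $u+M\rho<U$, and that for $v=u+i\rho$ with $0\le i<M$,
\begin{align*}
p_1(t-\tau;v+\lambda_1\tau,v+\lambda_1\tau+\rho)&\ge(\alpha/d+\eps)\rho,\\
\tfrac1d\Delta(t-\tau;v+\lambda_d\tau,v+\lambda_d\tau+\rho)&\le(\alpha/d+\eps/3)\rho .
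\end{align*}
If $r\le\tau$ and $\beta(t,r,U)>0$, then Proposition \ref{twohist} applies at each of these $M$ depths. On summing, the terms involving $\beta$ telescope, and we find that
$$\tfrac23M\eps\rho\le h\tau+2bMr\le\tfrac13M\eps\rho+2bMr.$$
Hence $\beta(t,r,U)=0$ for all sufficiently small $r$, which implies \eqref{noloss}.

In the remaining case $\partial_uf(t,u)\in\{0,d\}$ for almost every $u\in(0,U)$. Since \eqref{saturated} fails, there are points of differentiability $(t,v)$ and $(t,v')$, with $0<v<v'<U$, at which this derivative is $0$ and $d$ respectively. Let $\tau$ be small and $s=t-\tau$. For $u\in[v,v']$ and all small $\rho$, \eqref{tube} and Proposition \ref{proj}(1) give
$$\Delta(t;u,u+\rho)=\bH(X\mid C)\ge\tfrac1d\Delta(s;u_1,u_1+\rho).$$
So, for almost every such $u$, the vanishing of $\partial_uf(t,u)$ forces that of $\partial_uf(s,u+\lambda_1\tau)$. The only other value of $\partial_uf(t,u)$ is the largest possible one. Thus $\partial_uf(t,u)\ge\partial_uf(s,u+\lambda_1\tau)$ almost everywhere on $[v,v']$, and integration gives
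$$f(t,v')-f(t,v)\ge f(s,v')-f(s,v)+d\lambda_1\tau+o(\tau).$$
The lower bound in \eqref{transport} at depth $v$, together with $\beta\le h\tau$, gives
$$f(t,v)\ge f(s,v)+o(\tau).$$
The upper bound at depth $v'$ gives
$$f(t,v')+\beta(t,\tau,v')-h\tau\le f(s,v')+o(\tau).$$
These three inequalities show that $\beta(t,\tau,v')\le(h-d\lambda_1)\tau+o(\tau)$. Since $h\le d\lambda_1$ by Proposition \ref{start}, we again obtain \eqref{noloss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Proposition \ref{start} there is a largest $t^*\in[1,L]$ with $f(t^*,U)=ht^*$. Since $f(t^*,U)\le dU$, we have $t^*\le dU/h<L$. We claim that
\begin{equation}\label{goal}
f(t^*,ht^*/d)=ht^*.
\end{equation}
If not, then by continuity $f(t,f(t,U)/d)<f(t,U)$ for all $t$ in some interval $[t^*,t']$ with $t^*<t'<L$. So \eqref{saturated} fails on this interval. By Proposition \ref{dichotomy} and Fubini's theorem, for almost every $u\in(U,U+1)$,
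$$f(t',u)\ge f(t^*,u)+h(t'-t^*)\ge ht'.$$
Letting $u\to U$ we get $f(t',U)=ht'$, contrary to the choice of $t^*$.

Put $n=n(t^*)$. By \eqref{goal}, the set $\cA^nx$ meets at least $e^{hn-o(n)}$ dyadic cubes of side $e^{-hn/d+o(n)}$. Its $e^{-hn/d}$-neighbourhood therefore has measure $e^{-o(n)}$. This contradicts the assumption that the proposition fails for all of the $N$ under consideration.
\end{proof}

\subsection{Proof of Theorem \ref{cover}}
Bekka and Guivarc'h \cite{BG} proved that a group of automorphisms of $\T^d$ has a spectral gap unless it acts through a virtually abelian group on some non-trivial quotient torus. Strong irreducibility excludes this. Hence there is a finite symmetric set $\mathcal G\subset\Gamma$ whose averaging operator $P$ has norm at most $\theta\in(0,1)$ on the space $L^2_0(\T^d)$ of functions with mean zero. Let $K_1=\max_{\gamma\in\mathcal G}\|\gamma\|$. If $E\subset\T^d$ is measurable and $E'$ is the complement of $\mathcal G^jE$, then $\langle P^j1_E,1_{E'}\rangle=0$, and so
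\begin{equation}\label{expand}
|E||E'|\le\theta^{2j}.
\end{equation}

Choose $\cA$ by Proposition \ref{schottky}, with $\eps/2$ in place of $\eps$. Let $\sigma>0$ be small in terms of $\eps$, $\cA$ and $\mathcal G$, and put $\eta=\sigma\log(1/\theta)$. Given $Q$, let $N$ be the largest integer with $e^{AN}\le Q$. For large $Q$, condition \eqref{dioph} implies \eqref{dioph2}. Let $n$ and the neighbourhood $E$ be provided by Proposition \ref{key}, and put
$$j=\lceil\sigma n\rceil,\qquad T=K^nK_1^j.$$
By \eqref{expand}, the complement of $\mathcal G^jE$ has measure at most $\theta^{\sigma n}$. Every point of $\mathcal G^jE$ lies within
$$K_1^je^{-hn/d}\le K_1^jK^{-(\delta-\eps/2)n/d}<T^{-\delta/d+\eps}$$
of $\Gamma_Tx$, provided that $\sigma$ is small enough and $n$ is large. Since $\log T\asymp n\asymp\log Q$, the theorem follows.\qed

\section{Chebyshev's Theorem on the Torus}

\noindent To apply Theorem \ref{cover} we observe that every irrational $x$ satisfies \eqref{dioph} for arbitrarily large $Q$. Let $\alpha$ be an irrational coordinate of $x$, let $p_k/q_k$ be a convergent to $\alpha$ with $q_k>8$, and take $Q=q_k/2$. For $q\le Q$ we have
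$$\Big|\alpha-\frac pq\Big|\ge\frac1{qq_k}-\frac1{q_k^2}\ge\frac1{4Q^2}>Q^{-3}.$$
So, for each $\eps>0$, the conclusion of Theorem \ref{cover} holds for an unbounded set of $T$.

\begin{proof}[Proof of Theorem \ref{main}]
Note that $\delta>0$, since $\Gamma$ contains a free semigroup on at least two generators. Let $0<\eps<\delta/d$. The measure of the uncovered set in Theorem \ref{cover} tends to zero, so almost every $y$ is covered for an unbounded set of $T$. If $y\notin\Gamma x$ this requires infinitely many different $\gamma$. Thus
\begin{equation}\label{full}
\limsup_{\gamma\in\Gamma}B\big(\gamma x,\|\gamma\|^{-\delta/d+\eps}\big)\quad\text{has full measure.}
\end{equation}
Together with \eqref{trivial} this proves the first assertion.

For the second we use the Mass Transference Principle of Beresnevich and Velani \cite{BV}. It implies that if $r_i\to0$, $0<s<d$, and the balls $B(z_i,r_i^{s/d})$ have a limsup set of full measure, then the limsup set of the balls $B(z_i,r_i)$ has Hausdorff dimension at least $s$. With radii $\|\gamma\|^{-w}$, \eqref{full} gives the lower bound $(\delta-d\eps)/w$, and we let $\eps\to0$. In the other direction, for $w'<w$ our set is contained in the limsup set of the balls $B(\gamma x,\|\gamma\|^{-w'})$. The sum of $\|\gamma\|^{-w's}$ converges for $s>\delta/w'$, so the dimension is at most $\delta/w$.
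\end{proof}

\begin{proof}[Proof of Theorem \ref{alltargets}]
Let $\eps>0$ be small, take $\cA$ and $K$ from Proposition \ref{schottky}, and let $\mu_n$ be the uniform measure on $\cA^n$. The stabilizers in $\SL_2(\Z)$ of non-zero integer vectors are amenable. It follows that the norm of $\mu_n$ acting on $L^2_0(\T^2)$ is at most its norm in the regular representation (see \cite[\S3]{Fi}). The virtually free group $\SL_2(\Z)$ has the rapid decay property \cite{Ha,Jo}: convolution by a function supported on words of length $O(n)$ has norm at most $n^{O(1)}$ times the $\ell^2$ norm of that function. Consequently
$$\|\mu_n\|_{L_0^2(\T^2)}\le n^{O(1)}(\#\cA)^{-n/2}\ll K^{-(\delta/2-\eps)n}.$$
Given a large $M$, choose $n$ with $K^n\le M<K^{n+1}$. Arguing as for \eqref{expand}, we see that if $|E|\ge1/2$ then $\Gamma_ME$ meets every ball of radius $M^{-\delta/2+2\eps}$.

Let $T$ be one of the large values provided by Theorem \ref{cover}, let $E$ be the union of the balls in that theorem, and take $M=T^{\delta/(\delta+2)}$. Then every point of $\T^2$ lies within
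$$\rho=M^{-\delta/2+2\eps}+MT^{-\delta/2+\eps}\le2\,T^{-\delta^2/(2\delta+4)+2\eps}$$
of $\Gamma_{MT}x$. Applying this to a point at distance $2\rho$ from $y$, we find $\gamma\in\Gamma$ with
$$\|\gamma\|\le T^{(2\delta+2)/(\delta+2)}\qquad\text{and}\qquad0<\dist(\gamma x,y)\le3\rho .$$
As $T$ is unbounded we obtain infinitely many such $\gamma$. Letting $\eps\to0$ gives $\omega(x,y)\ge\delta^2/(4\delta+4)$.
\end{proof}

\end{document}
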